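\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\DD{\mathbb D}
\def\EE{\mathbb E}\def\GG{\mathbb G}\def\k{\mathbf k}
\def\Hc{\mathcal H}\def\Sc{\mathcal S}\def\Nc{\mathcal N}
\def\Tc{\mathcal T}\def\Cc{\mathcal C}
\def\eps{\varepsilon}\def\phi{\varphi}
\def\Re{\operatorname{Re}}\def\SS{\operatorname{SS}}
\def\Perv{\operatorname{Perv}}\def\Fl{\operatorname{Fl}}
\def\gr{\operatorname{gr}}\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}\def\Int{\operatorname{Int}}
\def\pf{\noindent{\sl Proof: }}

\title{Perverse sheaves over complex arrangements\\ and algebraic stratifications}
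\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kapranov and Schechtman described perverse sheaves on a complexified real hyperplane
arrangement by matrix diagrams. We give a finite description by linear algebra which
needs neither real equations nor linear strata. A perverse sheaf on a Whitney stratified
algebraic subset of $\CC^n$ is the same as a single vector space with a finite family of
flags, in which adjacent flags have a prescribed relative position. This covers all finite
complex arrangements and, after passing to an affine bundle, all quasi-projective varieties.
We also prove that matrix diagrams themselves do not extend to complex arrangements.
\end{abstract}

\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

\paragraph*{}
Let $\Hc$ be a finite arrangement of hyperplanes in $\CC^n$, and let $\Perv(\CC^n,\Hc)$ be
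the category of perverse sheaves constructible with respect to its flats. When $\Hc$ has
real equations, Kapranov and Schechtman \cite{KS1,KS2} described this category by linear
algebra. The main theorem of \cite{KS2} identifies it with the category of
{\em matrix diagrams}. These are commutative diagrams of vector spaces $E_{A,B}$, the
hyperbolic stalks, indexed by pairs of real faces, in which certain arrows are invertible.
Dyckerhoff, Heine, Schneider and Tolmachov \cite[\S 5.2]{DHST} recently extended this
picture to derived categories and general coefficients, still for real arrangements.

For a general stratification, a quiver with relations is known to exist \cite{GMV}, but it
is obtained by inductive gluing \cite{MV} and is rarely explicit. One can also view perverse
sheaves as a subcategory of the cellular perverse sheaves of a triangulation \cite{Vyb}.
Riemann surfaces are treated in \cite{DKS}, where it is suggested that vanishing cycles at
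isolated critical points should be the basis of a theory in higher dimensions.

\paragraph*{}
In this paper we remove the assumption that the arrangement is real, and also the assumption
that the strata are linear. For an arrangement the answer is as follows. Choose a complex
quadratic form $q$ which is nondegenerate on the direction of every flat $L$. Let $\pi_L$ be
the $q$-orthogonal projection onto $L$, and put
\[
g_L(a)=\tfrac12\Re q(\pi_L(a)-a),\qquad a\in\CC^n .
\]
The real quadrics $g_L=g_M$ cut $\CC^n$ into finitely many chambers. In each chamber the
flats are totally ordered by the values $g_L$. Crossing a wall reverses this order inside
some blocks of consecutive flats. A {\em flag diagram} consists of:
\begin{itemize}
\item[(0)] One vector space $E$.
\item[(1)] For each chamber, a filtration of $E$ whose steps are labelled by the flats,
taken in the order of that chamber.
\end{itemize}
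There is one requirement:
\begin{itemize}
\item[(2)] The filtrations on the two sides of a wall agree between the blocks and are
opposite inside each block.
\end{itemize}
Our main result, Theorem \ref{thm:main}, says that perverse sheaves are equivalent to flag
diagrams, compatibly with duality. It holds for {\em every} Whitney stratification of an
algebraic subset of $\CC^n$, with the $g_L(a)$ replaced by the critical values of
$\frac12\Re q(z-a)$ on the strata. No relations arise in higher codimension, whatever the
singularities. Corollary \ref{cor:qp} extends the result to quasi-projective varieties.

For example, a perverse sheaf on $(\CC,0)$ becomes a space $E$ with four cyclically ordered
subspaces such that
\begin{equation}\label{eq:four}
E=U_1\oplus U_2=U_2\oplus U_3=U_3\oplus U_4=U_4\oplus U_1 .
\end{equation}

\paragraph*{}
Condition (2) involves direct sums, while the axioms of \cite{KS2} involve only
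commutativity and invertibility. It is natural to ask whether axioms of the latter kind
suffice for all complex arrangements. Theorem \ref{thm:no} shows that they do not. For
\[
(x^3-y^3)(y^3-z^3)(z^3-x^3)=0
\]
there is no such description by spaces of the size of hyperbolic stalks, over any indexing
category, if the diagram is to record the generic local system in the usual way. The precise
hypotheses are in Definition \ref{def:model}. We do not rule out diagrams made of spaces of
other sizes.

\paragraph*{}
The proof of Theorem \ref{thm:main} convolves a perverse sheaf with a Gaussian kernel. Up to
changes of variables this is Tamarkin's Fourier transform \cite{Tam}. It turns a perverse
sheaf into a quotient of a constant sheaf on $\CC^n\times\RR$, which gives the flags
(\S\ref{sec:to}). The main new step is the converse (\S\ref{sec:from}): flags which match
across walls always come from a perverse sheaf.

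Several ingredients are borrowed. Families of flags satisfying (2) are Stokes filtrations in
the sense of Deligne and Malgrange. In dimension one, Stokes data of Fourier transforms of
perverse sheaves are computed in \cite{DHMS}, Gaussian Stokes data are studied in \cite{Sab},
and (2) is the crossing condition of \cite{STZ}. In \S\ref{sec:from} we treat a family of
flags as a continuous map to a building, in the spirit of \cite{KNPS}.

\paragraph*{}
For a real arrangement, flag diagrams and matrix diagrams are different presentations of one
category. They are compared in \S\ref{sec:ex}. The price of generality is that our chambers
are semialgebraic sets rather than polyhedra.

\section{Generalities on stratifications and critical values}\label{sec:strat}

Let $V=\CC^n$, let $X\subset V$ be a closed algebraic subset, and let $\Sc$ be a finite
Whitney stratification of $X$ by smooth connected algebraic subvarieties. The set
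\[
\Lambda=\bigcup_{S\in\Sc}T^*_SV\ \subset\ V\times V^*
\]
is closed and algebraic, of pure dimension $n$. Let $\Lambda_\infty\subset V\times V^*$ be
the affine cone over the set of its points at infinity. It has dimension at most $n$, and it
contains all limits of sequences $\eps_j\lambda_j$ with $\lambda_j\in\Lambda$ and $\eps_j\to0$.
Both $\Lambda$ and $\Lambda_\infty$ are stable under rescaling of the covector.

\begin{defi}
A nondegenerate quadratic form $q$ on $V$ is {\em admissible} if the graph of the associated
symmetric map $V\to V^*$ meets $\Lambda_\infty$ only at $0$.
\end{defi}

\begin{prop}\label{prop:adm}
(a) A generic $q$ is admissible.

(b) We have $\langle\xi,z\rangle=0$ for all $(z,\xi)\in\Lambda_\infty$.
\end{prop}

\pf (a) For $(z,\xi)\ne0$, the symmetric maps taking $z$ to $\xi$ form an empty set or an
affine subspace of codimension $n$. The projectivization of $\Lambda_\infty$ has dimension at
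most $n-1$, so these subspaces lie in a proper subvariety.

(b) A nonzero point $(z,\xi)\in\Lambda_\infty$ is the leading coefficient of a meromorphic
arc $w^{-m}((z,\xi)+O(w))$ in $\Lambda$, with $m>0$. The Liouville form vanishes on this arc,
and its leading coefficient is $-m\langle\xi,z\rangle$. \qed

\medskip
Fix an admissible $q$, and write $q(\cdot,\cdot)$ for its bilinear form. We identify
$\xi\in V$ with the real covector $\Re q(\xi,\cdot)$, so that $\Lambda\subset V\times V$.
Norms and complex conjugates are taken in coordinates in which $q=\sum z_i^2$. Put
\[
\phi_a(z)=\tfrac12\Re q(z-a),\qquad p(z,\xi)=z-\xi,\qquad g(z,\xi)=\tfrac12\Re q(\xi).
\]
Since $d\phi_a(z)=z-a$, the fiber $\Lambda_a=\Lambda\cap p^{-1}(a)$ consists of the critical
points of $\phi_a$ on the strata, and $g(\Lambda_a)$ is the set of critical values.
Admissibility says that the kernel of $p$ meets $\Lambda_\infty$ only at $0$. Hence
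$p:\Lambda\to V$ is finite, and in particular proper.

Let $\Delta\subsetneq V$ be an algebraic subset outside which $p$ is an unramified covering,
and let $d$ be its degree. On a local sheet of this covering, $g$ is a real analytic function
of $a$. Since $q(\xi,dz)=0$ on $\Lambda$, we have
\begin{equation}\label{eq:dg}
dg=-\xi .
\end{equation}
Distinct points of $\Lambda_a$ have distinct $\xi$. So the difference of two branches of $g$
has nowhere vanishing differential.

Let $\Sigma$ be the union of $\Delta$ and the set of $a\notin\Delta$ at which two branches of
$g$ take the same value. It is closed, semialgebraic and nowhere dense. The finitely many
components of $V\setminus\Sigma$ are the {\em chambers}. Over a chamber we number the
branches so that $g_1<\dots<g_d$.

A {\em wall point} is a point of $\Sigma\setminus\Delta$ near which $\Sigma$ is a smooth real
hypersurface. The other points of $\Sigma$ form a closed semialgebraic set $\Sigma'$ of real
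codimension at least $2$. At a wall point, list the $d$ values of $g$ in nondecreasing order.
Call $m$ a {\em break} if $m\in\{0,d\}$ or if the $m$th value is smaller than the next one.
The branches between two consecutive breaks form a {\em block}. The difference of two
branches in a block vanishes along the wall and changes sign across it. So crossing the wall
reverses the order in each block.

\begin{ex}
Let $\Sc$ be the stratification of $V$ given by a finite arrangement of complex affine
subspaces, with flats $L$ (including $V$). Then $\Lambda=\bigcup T^*_LV$, and $q$ is
admissible if and only if it is nondegenerate on the direction of every flat. The sheets are
the flats, the branches of $g$ are the functions $g_L$ of the Introduction, and we may take
$\Sigma=\bigcup_{L\neq M}\{g_L=g_M\}$.
\end{ex}

\section{Generalities on sheaves and the Gaussian transform}

Let $\k$ be a commutative noetherian ring of finite global dimension, for instance a field
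or $\mathbb Z$. Let $D^b_\Sc(X)$ be the category of bounded complexes of sheaves of
$\k$-modules on $V$ which are supported in $X$ and whose cohomology sheaves are locally
constant on the strata, with finitely generated stalks. Let $\Perv(X,\Sc)$ be the heart of the
middle perverse t-structure. A local system on a closed stratum $S$ is perverse in degree
$-\dim S$.

We write $\SS$ for microsupport. We use freely its standard estimates under
non-characteristic inverse images, non-characteristic tensor products and proper direct
images \cite[\S5.4]{KaS}. We also use the following four facts.
\begin{itemize}
\item[(F1)] A bounded complex $F$ with finitely generated stalks lies in $D^b_\Sc(X)$ if and
only if $\SS(F)\subset\Lambda$ \cite[Prop.~8.4.1]{KaS}. Here complex Whitney stratifications
are $\mu$-stratifications by \cite{Tei,Tro}.

\item[(F2)] Let $F\in\Perv(X,\Sc)$, let $f$ be holomorphic, and let $z$ be an isolated point
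of the set where $df\in\Lambda$. Then the {\em Morse group}
$R\Gamma_{\{\Re f\le\Re f(z)\}}(F)_z$ is concentrated in degree $0$. This is the t-exactness
of vanishing cycles (\cite[Cor.~10.3.13]{KaS}, \cite[Ch.~6]{Sch}). If $\k$ is a field and
the graph of $df$ meets $\Lambda$ transversally at a smooth point lying in $T^*_SV$, its
dimension is the multiplicity $m_S(F)$ of $T^*_SV$ in the characteristic cycle.

\item[(F3)] Let $u:M\times W\to M$ be the projection, with $W$ a real vector space. Every
$(x;\xi)\in\SS(Ru_!G)$ is a limit of points $(x_j;\xi_j)$ for which there are
$(x_j,w_j;\xi_j,\eta_j)\in\SS(G)$ with $\eta_j\to0$ (Tamarkin; see \cite[Th.~1.16]{GS}).

\item[(F4)] Let $\gamma$ be a proper closed convex cone in $W$, with polar cone
$\gamma^\circ$. Let $\Nc$ be a subsheaf of a constant sheaf, generated by constant sections
over open sets $\Omega$ with $\Omega+\gamma=\Omega$. Then $\Nc$ is an inverse image from the
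$\gamma$-topology, so $\SS(\Nc)\subset W\times(-\gamma^\circ)$ \cite[\S3.5, Prop.~5.2.3]{KaS}.
\end{itemize}

Let $\pi:V\times\RR\to V$ be the projection, and let $\Tc\subset D^b(V\times\RR)$ consist of
the $G$ with $R\pi_!G=0$. We use coordinates $(z,s;\zeta,\sigma)$ and $(a,t;\alpha,\tau)$ on
two copies of $T^*(V\times\RR)$. Define $\Phi(G)$ by pulling $G$ back along
$(z,a,t)\mapsto(z,t-\phi_a(z))$ and taking the direct image with compact supports along $z$.
Define $\Psi(K)$ by pulling $K$ back along $(z,s,a)\mapsto(a,s+\phi_a(z))$ and taking the
direct image with compact supports along $a$. The next statement is a form of Tamarkin's
inversion formula \cite[\S3]{Tam}.

\begin{prop}\label{prop:inv}
The functors $\Phi$ and $\Psi[2n]$ are quasi-inverse autoequivalences of $\Tc$.
\end{prop}

\pf The complex $R\pi_!\Phi(G)$ is constant with value $R\Gamma_c(V\times\RR,G)$. So $\Phi$
preserves $\Tc$, and likewise $\Psi$ does. The stalk of the kernel of $\Psi\Phi$ at
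$(z',s',z,s)$ is the compactly supported cohomology of
$\{a:\ s'+\phi_a(z')=s+\phi_a(z)\}$. For $z\ne z'$ this set is a cooriented real affine
hyperplane. For $z=z'$ it is $V$ if $s=s'$, and is empty otherwise. So the kernel is an
extension of $\k_{\rm diag}[-2n]$ by $\k_{\{z\neq z'\}}[1-2n]$. The latter sheaf is constant
in $s'$, so it acts by zero on $\Tc$. The same argument applies to $\Phi\Psi$. \qed

\medskip
The {\em Gaussian transform} of $F$ is $K(F)=\Phi(F\boxtimes\k_{\{s\le0\}})$. Its stalks are
\begin{equation}\label{eq:stalk}
K(F)_{a,t}=R\Gamma_c(\{\phi_a\ge t\},F).
\end{equation}
Let $\widehat\Lambda\subset T^*(V\times\RR)$ be the union of the zero section and the set
\[
\{(p(\lambda),g(\lambda);\tau\xi,\tau):\ \lambda=(z,\xi)\in\Lambda,\ \tau<0\}.
\]
We call $\{(p(\lambda),g(\lambda))\}\subset V\times\RR$ the {\em front}.

\begin{prop}\label{prop:gauss}
(a) The functor $K:D^b_\Sc(X)\to\Tc$ is fully faithful, and $\SS(K(F))\subset\widehat\Lambda$.

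(b) Every semialgebraically constructible $K\in\Tc$ with $\SS(K)\subset\widehat\Lambda$ is
isomorphic to $K(F)$ for some $F\in D^b_\Sc(X)$.
\end{prop}

\pf (a) The functor $F\mapsto F\boxtimes\k_{\{s\le0\}}$ is fully faithful and takes values in
$\Tc$. So the first claim follows from Proposition \ref{prop:inv}.

Let $(a,t;\alpha,\tau)\in\SS(K(F))$. By (F3) there are $(a_j,t_j)\to(a,t)$,
$(z_j,\zeta_j)\in\Lambda$ and $\sigma_j\le0$ such that
\[
\zeta_j-\sigma_j(z_j-a_j)\to0,\qquad\sigma_j(z_j-a_j)\to\alpha,\qquad\sigma_j\to\tau,
\]
and $t_j=\phi_{a_j}(z_j)$ whenever $\sigma_j\ne0$. If $\tau\ne0$, then
$(z_j,\zeta_j/\sigma_j)$ converges to a point $\lambda=(z,z-a)\in\Lambda$, with $t=g(\lambda)$
and $\alpha=\tau(z-a)$. If $\tau=0$ and $\alpha\ne0$, then $\sigma_j(z_j,\zeta_j/\sigma_j)$
converges to $(\alpha,\alpha)\in\Lambda_\infty$. This contradicts admissibility.

(b) Put $G=\Psi(K)[2n]$. It lies in $\Tc$ and is semialgebraically constructible. Let
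$(z,s;\zeta,\sigma)\in\SS(G)$ with $\sigma\ne0$. By (F3) there are $(z_j,s_j)\to(z,s)$,
points $(z'_j,\xi_j)\in\Lambda$ and negative numbers $\tau_j\to\sigma$ such that, with
$a_j=z_j'-\xi_j$,
\[
\tau_j(z'_j-z_j)\to0,\qquad\tau_j(z_j-a_j)\to\zeta,\qquad
s_j=\tfrac12\Re q(\xi_j)-\phi_{a_j}(z_j).
\]
Hence $z_j'\to z$ and $\xi_j\to\zeta/\sigma$. We conclude that
\begin{equation}\label{eq:ssG}
s=0,\qquad\sigma<0,\qquad(z,\zeta)\in\Lambda .
\end{equation}
So on $\{s<0\}$ and on $\{s>0\}$ the complex $G$ is pulled back from complexes $F$ and $F_+$
on $V$. Since $ds\notin\SS(G)$, we have $R\Gamma_{\{s\ge0\}}(G)|_{s=0}=0$. Therefore
$G_{\{s\le0\}}\simeq F\boxtimes\k_{\{s\le0\}}$. Now $0=R\pi_!G\simeq F_+[-1]$, so
$G\simeq F\boxtimes\k_{\{s\le0\}}$.

Let $\psi$ be a $C^1$ function with $\psi(z)=0$ and $(z,d\psi(z))\notin\Lambda$. Near $(z,0)$
the set $\{\psi<s\le0\}$ projects onto $\{\psi<0\}$ with intervals as fibers. Thus
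\[
R\Gamma_{\{\psi\ge0\}}(F)_z\simeq R\Gamma_{\{\psi-s\ge0\}}(G)_{(z,0)},
\]
and this vanishes by \eqref{eq:ssG}. So $\SS(F)\subset\Lambda$, and (F1) applies. \qed

\section{Flag diagrams and the main result}

\begin{defi}\label{def:flag}
A {\em flag diagram} of type $(\Sc,q)$ consists of:
\begin{itemize}
\item[($D0$)] A finitely generated $\k$-module $E$.
\item[($D1$)] For each chamber $C$, submodules
$0=E^C_0\subset E^C_1\subset\dots\subset E^C_d=E$.
\end{itemize}
At each wall point, with chambers $C$ and $C'$ on its two sides, we require:
\begin{itemize}
\item[($D2'$)] $E^C_m=E^{C'}_m$ for every break $m$.
\item[($D2''$)] If $m<m'$ are consecutive breaks and $m<i<m'$, then
\[
E^C_{m'}/E^C_m\ =\ E^C_i/E^C_m\ \oplus\ E^{C'}_{m+m'-i}/E^C_m .
\]
\end{itemize}
A morphism is a linear map which preserves all the submodules. We write $\Fl(\Sc,q)$ for the
resulting category.
\end{defi}

These conditions depend only on $C$, $C'$ and the set of breaks, so there are finitely many
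of them. If $\lambda$ is the $i$th sheet over $C$, we put $\gr_\lambda E=E^C_i/E^C_{i-1}$.

The form $-q$ is admissible and has the same chambers, with the order of the sheets reversed.
When $\k$ is a field, we therefore have a duality
\begin{equation}\label{eq:dual}
\Fl(\Sc,q)\longrightarrow\Fl(\Sc,-q),\qquad E\mapsto E^*,\quad(E^*)^C_i=(E^C_{d-i})^\perp .
\end{equation}

\begin{thm}\label{thm:main}
For every Whitney stratified algebraic subset $(X,\Sc)$ of $\CC^n$ and every admissible $q$,
there are quasi-inverse equivalences
\[
\EE:\Perv(X,\Sc)\ \rightleftarrows\ \Fl(\Sc,q):\GG .
\]
If $\k$ is a field, then $\dim\gr_\lambda\EE(F)=m_S(F)$ for $\lambda\in T^*_SV$, and $\EE$
takes Verdier duality to the duality \eqref{eq:dual}.
\end{thm}

\section{From a perverse sheaf to a flag diagram}\label{sec:to}

We first show that $\phi_a$ has no critical points at infinity.

\begin{lem}\label{lem:ball}
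Fix $a\in V$ and $T>0$, and let $B$ be a sufficiently large closed ball centered at $0$.
Let $F\in D^b_\Sc(X)$.

(a) At the points of $\partial B$ with $|\phi_a|\le T$, the sphere is non-characteristic for
$\Lambda$, and $\pm d\phi_a\notin\Lambda+T^*_{\partial B}V$.

(b) The complexes $R\phi_{a!}(F_{V\setminus B})$ and $R\phi_{a!}(F_{V\setminus\Int B})$ are
locally constant on $(-T,T)$.
\end{lem}

\pf We claim that for $|z|$ large and $|\phi_a(z)|\le T$ there is no point
\[
(z,\ \sigma(z-a)+\rho\bar z)\in\Lambda,\qquad(\sigma,\rho)\in\RR^2\setminus\{0\}.
\]
Otherwise take a sequence of such points with $|z|\to\infty$ and $|\sigma|+|\rho|=1$, and
divide by $|z|$. We get a limit $(z,\sigma z+\rho\bar z)\in\Lambda_\infty$ with $|z|=1$ and
$\Re q(z)=0$. Proposition \ref{prop:adm}(b) gives $\rho=0$. Then $(z,z)\in\Lambda_\infty$,
which contradicts admissibility. This proves the claim, and hence (a).

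Let $F'$ be either complex in (b) before the direct image. Over $\{|\phi_a|<T\}$ its
microsupport lies in $\Lambda$ outside $B$, and in $\Lambda+T^*_{\partial B}V$ along
$\partial B$. Apply (F3) to the image of $F'$ under the graph embedding of $\phi_a$. A nonzero
covector $(t;\sigma)\in\SS(R\phi_{a!}F')$ with $|t|<T$ would give
$(z_j,\zeta_j)\in\SS(F')$ and $\sigma_j\to\sigma$ such that
\[
\phi_a(z_j)\to t,\qquad\zeta_j-\sigma_j(z_j-a)\to0 .
\]
If the $z_j$ are bounded, a limit point contradicts the claim. If they are unbounded,
division by $|z_j|$ contradicts admissibility. \qed

\begin{prop}\label{prop:pure}
Let $F\in\Perv(X,\Sc)$. Then $K(F)$ is a sheaf in degree $0$. It is the quotient of a constant
sheaf, with finitely generated stalk $E$, by a subsheaf $\Nc$ with these properties:
\begin{itemize}
\item[($N1$)] $\Nc$ is locally constant off the front. It is $0$ below the front and $E$
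above it.
\item[($N2$)] $\Nc_{a,t}$ increases with $t$, and $\Nc_{a,t}=\Nc_{a,t-\eps}$ for small
$\eps>0$.
\end{itemize}
Moreover, $\Nc_{a,t+\eps}/\Nc_{a,t}$ is the direct sum of the Morse groups of $\phi_a$ at the
critical points with value $t$.
\end{prop}

\pf Fix $a$ and put $H=R\phi_{a!}F$, so that $K(F)_{a,t}=R\Gamma_c([t,\infty),H)$. Take $T$
large, and take a ball $B$ as in Lemma \ref{lem:ball} whose interior contains all critical
points. On $(-T,T)$, the complex $H$ differs from $H_B=R\phi_{a*}(F_B)$ by a locally constant
complex. By properness and Lemma \ref{lem:ball}(a), $H_B$ is locally constant there away from
the critical values.

A constant complex has no compactly supported cohomology on a half-open interval. Hence
$K(F)_{a,t}$ vanishes for $t\gg0$, and it does not change as $t$ runs through an interval
$(t',t'']$ between consecutive critical values. At a critical value $t$, the fiber of the
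restriction map $K(F)_{a,t}\to K(F)_{a,t+\eps}$ is
\[
R\Gamma_c([t,t+\eps),H_B)\simeq R\Gamma_{(-\infty,t]}(H_B)_t\simeq
R\Gamma\bigl(\phi_a^{-1}(t),R\Gamma_{\{\phi_a\le t\}}F_B\bigr).
\]
By Lemma \ref{lem:ball}(a), this is the direct sum of the Morse groups at the critical points
with value $t$. It lies in degree $0$ by (F2). Descending induction on $t$ shows that all
stalks of $K(F)$ lie in degree $0$ and that the restriction maps are surjective.

By Proposition \ref{prop:gauss}(a), $K(F)$ is locally constant off the front. The region
below the front is contractible, so $K(F)$ is constant there, with some stalk $E$. Over a
bounded set of $a$, and for $T\gg0$, restriction from $\{\phi_a\ge-T\}$ to $\{\phi_a\ge t\}$
is a morphism from the constant sheaf $E$ onto $K(F)$ on $\{t\geq -T\}$. These morphisms are
compatible, and their kernel has the stated properties. \qed

\medskip
For a chamber $C$, put $E^C_i=\Nc_{a,t}$, where $a\in C$ and $g_i(a)<t<g_{i+1}(a)$, with
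$g_0=-\infty$ and $g_{d+1}=+\infty$. By ($N1$), this does not depend on $(a,t)$.

\begin{prop}
The submodules $E^C_i$ form a flag diagram $\EE(F)$.
\end{prop}

\pf Let $b$ be a wall point. If $m$ is a break, the region between the $m$th and the
$(m+1)$st branch near $b$ is connected and misses the front. This gives ($D2'$).

Let $m<i<m'$ be as in ($D2''$), and let $t_0$ be the common value of the block at $b$.
Restrict $\Nc$ to the plane $I\times\RR$, where $I$ is a short segment through $b$ transversal
to the wall. This restriction is non-characteristic, since $\tau\ne0$ on nonzero covectors of
$\widehat\Lambda$. The branches of the block give curves through $o=(b,t_0)$ with distinct
slopes. The nonzero covectors of the microsupport at $o$ are conormal to these curves.

Draw a line through $o$ whose slope lies strictly between those of the $i$th and the $(i+1)$st
branch over $C$. Let $\Pi$ be a small open half-disk above this line. The conormal to the
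line is not in the microsupport, so
\[
E^C_m=\Nc_o\ \simeq\ R\Gamma(\Pi,\Nc).
\]
The curves cut $\Pi$ into sectors. From one sector to the next, the stalks of $\Nc$ increase
from $E^C_i$ to $E^C_{m'}$ and then decrease to $E^{C'}_{m+m'-i}$. On each curve the stalk is
that of the sector below it. Hence $R\Gamma(\Pi,\Nc)$ is the complex
\[
E^C_i\oplus E^{C'}_{m+m'-i}\longrightarrow E^C_{m'}
\]
in degrees $0$ and $1$. So this map is surjective with kernel $E^C_m$, which is ($D2''$). \qed

\medskip
Over $V\setminus\Delta$ the graph of $d\phi_a$ is transversal to $\Lambda$. So the formula for
$\dim\gr_\lambda$ in Theorem \ref{thm:main} follows from Proposition \ref{prop:pure} and (F2).

\section{From a flag diagram to a perverse sheaf}\label{sec:from}

Let $E$ be a flag diagram. For $0\ne v\in E$ and $a$ in a chamber $C$, put
\[
\nu_v(a)=g_i(a),\qquad i=\min\{j:\ v\in E^C_j\},
\]
and put $\nu_0=-\infty$. Only finitely many functions $\nu_v$ occur, and they are
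semialgebraic.

Call a segment {\em good} if its ends lie in chambers and it misses $\Sigma'$. Since $\Sigma'$
has codimension at least $2$, a generic segment from a given point of a chamber is good.
A good segment meets $\Sigma$ in finitely many points, because the differences of the
branches are analytic along it and nonzero at its ends.

\begin{lem}\label{lem:lip}
For $v\neq0$, the function $\nu_v$ extends to a locally Lipschitz function on $V$, and
$\nu_v(a)\in g(\Lambda_a)$ for all $a$.
\end{lem}

\pf By ($D2'$), the block containing the index of $v$ is the same on both sides of a wall.
So $\nu_v$ is continuous at wall points. Along a good segment it is therefore continuous and
piecewise equal to a branch of $g$. By \eqref{eq:dg} and properness of $p$, the differentials
of the branches are locally bounded on $V$. This gives the Lipschitz bound on a dense set,
and hence the extension. The last claim follows from properness of $p$. \qed

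\medskip
Let $\Nc(E)$ be the subsheaf of the constant sheaf $E$ on $V\times\RR$ with stalks
\[
\Nc(E)_{a,t}=\{v:\ \nu_v(a)<t\},
\]
and let $K(E)$ be the quotient. Then $\Nc(E)$ satisfies ($N1$) and ($N2$), and $K(E)$ is
semialgebraically constructible. On each vertical line, $K(E)$ is an iterated extension of
constant sheaves on closed half-lines. So $K(E)\in\Tc$.

We must bound the microsupport of $K(E)$ over all of $V$, although the axioms concern only
wall points. The key step is that the filtrations split near any point, according to the
differentials of the branches.

\begin{lem}\label{lem:split}
Fix $(a_0,t_0)$ and $\eps>0$. Let $\lambda_c=(z_c,\xi_c)$, $1\le c\le r$, be the points of
$\Lambda_{a_0}$ with $g(\lambda_c)=t_0$, and put $\ell_c=-\Re q(\xi_c,\cdot)$. There are
submodules $E^-\subset E^+$ of $E$, a decomposition $E^+/E^-=\bigoplus_c E_c$, and a ball
$U'$ around $a_0$ such that:

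(a) Near $(a_0,t_0)$ we have $E^-\subset\Nc(E)\subset E^+$. On $U'$, the function $\nu_v$ for
$v\in E^+\setminus E^-$ depends only on the class of $v$ in $E^+/E^-$.

(b) For $v_c\in E_c$ we have $\nu_{\sum v_c}=\max_c\nu_{v_c}$ on $U'$.

(c) For $0\ne v\in E_c$, the function $\nu_v-\ell_c$ is $\eps$-Lipschitz on $U'$.
\end{lem}

\pf {\em Step 1: clusters.} Choose $\eta>0$ smaller than half of every gap between critical
values at $a_0$. Since $p$ is finite, there is a ball $U$ centered at $a_0$ whose preimage in
$\Lambda$ is a disjoint union of open sets, one around each point of $\Lambda_{a_0}$. We call
these sets {\em clusters}. We may assume that on each cluster $\xi$ and $g$ stay within less
than $\eps$ and $\eta$, respectively, of their values at that point.

By Lemma \ref{lem:lip}, the submodules $E^\pm=\{v:\nu_v(a)<t_0\pm\eta\}$ do not depend on
$a\in U$. They satisfy (a). We replace $E$ by $E^+/E^-$ and keep only the clusters of
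$\lambda_1,\dots,\lambda_r$. The wall conditions over $U$ still hold.

The $\ell_c$ are distinct. So we can choose a unit vector $w$, and number the clusters, so
that $\ell_1(w)<\dots<\ell_r(w)$. We may assume $\eps$ small compared with the differences of
these numbers. Then \eqref{eq:dg} gives the following property.
\begin{itemize}
\item[($*$)] In any direction close to $w$, a branch in a higher cluster has a larger
derivative than a branch in a lower cluster.
\end{itemize}

{\em Step 2: two filtrations.} Choose generic points $a^\pm\in U\setminus\Sigma$ close to
$a_0\pm\delta w$, for a small $\delta>0$. The half-open segments $[a^\pm,a_0)$ miss $\Delta$.
A lift of such a segment to the cluster $c$ tends to $\lambda_c$, so $g$ tends to $t_0$ along
it. By ($*$), the clusters appear in increasing order over $a^+$ and in decreasing order over
$a^-$. Let $P_c$ be the member of the flag at $a^+$ given by the clusters $\le c$. Let $Q_c$
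be the member of the flag at $a^-$ given by the clusters $\ge c$.

{\em Step 3: propagation.} For a submodule $M\subset E$ and a sheet $\lambda$ over a point
$a\in U\setminus\Sigma$, the induced filtration gives $\gr_\lambda M\subset\gr_\lambda E$.
Say that $M$ has {\em type $\ge c$ at $a$} if $\gr_\lambda M=\gr_\lambda E$ for $\lambda$ in
the clusters $\ge c$, and $\gr_\lambda M=0$ for all other $\lambda$. Define {\em type $\le c$}
in the same way.

We claim that type $\ge c$ is preserved along a good segment in $U$ with direction close to
$w$. It suffices to consider one crossing from $C$ to $C'$ and one block, with breaks
$m<m'$. Let $\overline M$ be the image of $M\cap E^C_{m'}$ in $E^C_{m'}/E^C_m$. By ($*$), the
sheets of the block which belong to the clusters $\ge c$ are the lowest ones before the
crossing. Say they occupy the positions $m+1,\dots,i$. The assumption on $M$ then says that
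$\overline M=E^C_i/E^C_m$. After the crossing these sheets are the highest in the block, and
by ($D2''$) the module $\overline M$ is a complement to $E^{C'}_{m+m'-i}/E^C_m$. So its graded
pieces are zero in the positions up to $m+m'-i$, and are full in the higher positions. This
proves the claim. Symmetrically, type $\le c$ is preserved in directions close to $-w$.

{\em Step 4: splitting.} Let $U'$ be a ball around $a_0$, so small that for $a\in U'$ the
segments $[a^-,a]$ and $[a,a^+]$ have directions close to $w$. For generic $a\in U'$ both are
good. By Step 3, $Q_c$ has type $\ge c$ at $a$ and at $a^+$, and $P_c$ has type $\le c$ at
$a$. The statement at $a^+$ means that $E=P_{c-1}\oplus Q_c$. Therefore
\[
E=\bigoplus_c E_c,\qquad E_c=P_c\cap Q_c .
\]
The statements at $a$ show that, for $0\ne v\in E_c$, the value $\nu_v(a)$ is given by a sheet
of the cluster $c$. Now (c) follows from \eqref{eq:dg} as in Lemma \ref{lem:lip}. Also, at
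generic points the nonzero $v_c$ give distinct values $\nu_{v_c}(a)$. So (b) holds at generic
points, and by continuity it holds on $U'$. \qed

\begin{prop}\label{prop:ss}
We have $\SS(K(E))\subset\widehat\Lambda$.
\end{prop}

\pf It suffices to treat $\Nc(E)$. By Lemma \ref{lem:split}(a,b), near $(a_0,t_0)$ its
quotient by the constant sheaf $E^-$ is a direct sum $\bigoplus\Nc_c$. Here $\Nc_c$ is
generated by the sections $v\in E_c$ over the open sets $\{t>\nu_v(a)\}$.

Extend the functions $\nu_v-\ell_c$ from a smaller closed ball to $V$ by composing with the
nearest point retraction. They remain $\eps$-Lipschitz. The open sets $\{t>\nu_v(a)\}$ are
then stable under the cone $\{t\ge\ell_c(a)+\eps|a|\}$. By (F4), every covector of
$\SS(\Nc_c)$ at $(a_0,t_0)$ satisfies
\[
\tau\le0,\qquad|\alpha-\tau\xi_c|\le\eps|\tau| .
\]
Since $\eps$ is arbitrary, the result follows. \qed

\medskip
By Proposition \ref{prop:gauss}, there is a functorial object $F=\GG(E)$ of $D^b_\Sc(X)$ with
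$K(F)\simeq K(E)$.

\begin{prop}
The complex $\GG(E)$ is perverse, and $\EE$ and $\GG$ are quasi-inverse.
\end{prop}

\pf By Proposition \ref{prop:pure}, the functor $K$ takes perverse sheaves to sheaves. So
$K({}^pH^iF)\simeq H^iK(F)$ for every $F\in D^b_\Sc(X)$. For $F=\GG(E)$ the right side vanishes
when $i\ne0$. Since $K$ is fully faithful, $F$ is perverse.

A subsheaf satisfying ($N1$) and ($N2$) is determined by its stalks over the chambers. Hence
$K(\EE(F))\simeq K(F)$ naturally in $F$, that is, $\GG\EE\simeq{\rm Id}$.

It remains to show that $E\mapsto K(E)$ is fully faithful. A morphism $K(E)\to K(E')$ is given
below the front by a linear map $f:E\to E'$. By ($N2$), a section of $K(E')$ over a vertical
line vanishes if it vanishes for $t\ll0$. So the morphism is induced by $f$ everywhere.
Finally, a linear map $f$ induces a morphism exactly when it takes $\Nc(E)$ to $\Nc(E')$, that
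is, when it preserves the flags. \qed

\section{Verdier duality and the flags}

In this section $\k$ is a field, and $\DD$ denotes Verdier duality.

\begin{prop}
The flag diagram of $\DD F$ with respect to $-q$ is naturally isomorphic to $\EE(F)^*$.
\end{prop}

\pf Let $U$ be a ball which meets every chamber, and choose $T$ with $|g|<T$ over
$\overline U$. For $a\in U$, the underlying spaces of the two diagrams are
\[
E=H^0_c(\{-T\le\phi_a<T\},F),\qquad E'=H^0_c(\{-T<\phi_a\le T\},\DD F).
\]
The two sets meet in an open subset of $V$. So cup product and the trace give a pairing
$E\otimes E'\to\k$. As $a$ varies this is a morphism of constant sheaves on $U$, so the pairing
does not depend on $a$. For a non-critical $t\in(-T,T)$, the corresponding members of the
flags are
\[
H^0_c(\{-T\le\phi_a<t\},F)\subset E,\qquad H^0_c(\{t<\phi_a\le T\},\DD F)\subset E' .
\]
They are orthogonal, because the two sets are disjoint.

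By Lemma \ref{lem:ball}(b), applied with $T+1$, we may replace $F$ by $F_B$ and $\DD F$ by
$(\DD F)_{\Int B}$ in all these groups. By Lemma \ref{lem:ball}(a), these two complexes are
dual over $\{|\phi_a|<T+1\}$. So their direct images are dual complexes on an interval, and
are locally constant near $\pm T$ and $t$. Verdier duality on the line now gives a perfect
pairing between
\[
H^0_c(\{-T\le\phi_a<t\},F)\quad\text{and}\quad H^0_c(\{-T<\phi_a\le t\},\DD F),
\]
also for $t=T$. The case $t=T$ gives $E'\simeq E^*$. For other $t$, the second group is the
quotient of $E'$ by the member of its flag. So the orthogonal subspaces above have
complementary dimensions, and each is the annihilator of the other. \qed

\medskip
Theorem \ref{thm:main} is now proved.

\section{Examples and complements}\label{sec:ex}

\paragraph{The line with one singular point.}
Take $V=\CC$, stratified by $0$ and its complement, and $q=z^2$. The branches are $0$ and
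$\frac12\Re a^2$. There are four chambers, each carrying one subspace, and we obtain
\eqref{eq:four}. In \cite{KS1} the same category is given by maps
$\delta_\pm:E_\pm\to E_0$ and $\gamma_\pm:E_0\to E_\pm$, with $\gamma_\pm\delta_\pm={\rm Id}$
and $\gamma_\pm\delta_\mp$ invertible. The two descriptions correspond by taking $E=E_0$ and
\[
(U_1,U_2,U_3,U_4)=({\rm Im}\,\delta_+,\ {\rm Ker}\,\gamma_+,\ {\rm Im}\,\delta_-,\
{\rm Ker}\,\gamma_-).
\]

\paragraph{Comparison with matrix diagrams.}
Let $\k$ be a field and let $\Hc$ be a real linear arrangement. The form $q=-\sum z_i^2$, in
real coordinates, is admissible. Let $(E_{A,B})$ be the matrix diagram of $F$, and let $E$ be
its flag diagram. By \cite[\S7]{KS2}, we have $E_{0,B}=H^0_{\RR^n}(F)_a$ for $a\in B$, and
$E_{A,B}\simeq E_{0,B\circ A}$, where $\circ$ is the Tits product.

\begin{prop}\label{prop:real}
We have $E\simeq E_{0,0}$, and $E/\Nc_{a,0}\simeq E_{0,B}$ for $a\in B$. In particular,
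\[
\dim E_{A,B}=\sum_{L\supset B+iA}m_L(F),
\]
where $L$ runs over the complex flats.
\end{prop}

\pf For real $a$ all critical values are $\le0$, and the only critical point with value $0$
is $a$. Write $z=x+iy$. By Proposition \ref{prop:pure},
\[
E/\Nc_{a,0}=H^0_{\{|y|\le|x-a|\}}(F)_a .
\]
Near $a$ the complex $F$ is conic. For $0<c\le1$, the form $|y|^2-c^2|x-a|^2$ is nondegenerate
on every flat through $a$. So the boundaries of the cones $\{|y|\le c|x-a|\}$ are
non-characteristic away from $a$. Non-characteristic deformation on a small sphere
\cite[Prop.~2.7.2]{KaS} lets us shrink these cones to $\RR^n$. This gives
$E/\Nc_{a,0}\simeq E_{0,B}$. For $a=0$ we have $\Nc_{0,0}=0$.

Moving $a$ slightly into a chamber shows that $\dim E/\Nc_{a,0}=\sum_{L\ni a}m_L(F)$. Finally,
a flat contains $B\circ A$ if and only if it contains $B+iA$. \qed

\paragraph{Quasi-projective varieties.}
Let $X$ be a quasi-projective complex variety with an algebraic Whitney stratification $\Sc$.
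By Jouanolou's lemma \cite[Lemme 1.5]{Jou}, there is a Zariski locally trivial bundle
$\widetilde X\to X$ whose fibers are affine spaces and whose total space is affine. Embed
$\widetilde X$ in some $\CC^n$, and let $\widetilde\Sc$ be the inverse image of $\Sc$.

\begin{cor}\label{cor:qp}
For generic $q$ we have $\Perv(X,\Sc)\simeq\Fl(\widetilde\Sc,q)$.
\end{cor}

\pf The fibers are contractible and lie in strata. So pullback is an equivalence between the
constructible derived categories \cite[Prop.~2.7.8]{KaS}. After a shift it is t-exact. Now
apply Theorem \ref{thm:main}. \qed

\section{Matrix diagrams and non-real arrangements}

In this section $\k$ is an infinite field and $\Hc$ is a central complex arrangement in $V$.
Commutative diagrams on a poset, with some arrows required to be invertible, are the
representations of a localization of that poset. We allow any small category in its place.

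\begin{defi}\label{def:model}
A {\em matrix model} for $\Hc$ consists of a small category $\Cc$, a surjection
$e\mapsto L(e)$ from its objects to the flats, and a $\k$-linear equivalence
$F\mapsto(E_e(F))$ from $\Perv(V,\Hc)$ to the category of functors from $\Cc$ to
finite-dimensional vector spaces. We require:
\begin{itemize}
\item[(a)] $\dim E_e(F)=\sum_{L\supset L(e)}m_L(F)$.
\item[(b)] The pointwise tensor product of diagrams induces, up to isomorphism, the tensor
product of local systems on the open stratum.
\end{itemize}
\end{defi}

For real $\Hc$, the matrix diagrams of \cite{KS2} form a matrix model. Condition (a) is
Proposition \ref{prop:real}. Condition (b) holds because the part of a matrix diagram over the
open stratum is the generic local system.

\begin{thm}\label{thm:no}
The arrangement $(x^3-y^3)(y^3-z^3)(z^3-x^3)=0$ in $\CC^3$ has no matrix model.
\end{thm}

From now on $\Hc$ denotes this set of nine planes. Any two of them meet in a line which lies
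on exactly one more plane. The resulting twelve {\em triples} are the lines of an affine plane
over $\mathbb F_3$ with point set $\Hc$. For a nonempty $S\subset\Hc$, let $\mu_S$ be the
M\"obius function of its lattice of flats, and put
\begin{equation}\label{eq:r}
r(S)=\sum_L|\mu_S(L)|=2+2\sum_{D\text{ a triple}}\max(|D\cap S|-1,\,0).
\end{equation}
The second equality holds because the Poincar\'e polynomial of $S$ has degree at most $3$ and
vanishes at $-1$. For $Y\subset\{\pm\}^\Hc$, let $Y_S$ be the projection of $Y$ to
$\{\pm\}^S$. The theorem follows from the next two propositions.

\begin{prop}\label{prop:signs}
A matrix model gives a set $Y\subset\{\pm\}^\Hc$ such that:
\begin{itemize}
\item[($Y1$)] $|Y_S|=r(S)$ for every nonempty $S\subset\Hc$.
\item[($Y2$)] For every triple $D$, the two vectors missing from $Y_D$ are opposite.
\end{itemize}
\end{prop}

\pf {\em Step 1: rank one sheaves.} Put $m(F)=\sum_Lm_L(F)$. Let $t\in(\k^*)^\Hc$ be equal to
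$1$ outside $S$. Let $\mathcal L_t$ be the rank one local system with monodromies $t_H$ on
the complement of the planes of $S$, placed in degree $-3$. Let $j$ be the inclusion of this
complement, and let $I_t$ be the simple perverse extension of $\mathcal L_t$. M\"obius
inversion and duality show that the perverse sheaves $j_!\mathcal L_t$ and $Rj_*\mathcal L_t$
have multiplicities $|\mu_S(L)|$. So both have $m=r(S)$.

Call $t$ {\em nonresonant for $S$} if $\prod_{H\supset L}t_H\ne1$ for every flat $L\ne V$ of
$S$. In that case the local $\CC^*$-actions show that $j_!\mathcal L_t=Rj_*\mathcal L_t$, so
$m(I_t)=r(S)$. Suppose instead that $S$ is a triple, that all three $t_H$ differ from $1$, and
that their product is $1$. Then $j_!\mathcal L_t\ne Rj_*\mathcal L_t$, because a sphere with
three punctures has nonzero Euler characteristic. So in this case $m(I_t)<r(S)=6$.

{\em Step 2: a matrix.} Choose objects $u$ and $o$ with $L(u)=V$ and $L(o)=\{0\}$. The monoid
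$\End(u)$ acts on the line $E_u(I_t)$ by a character $\chi_t$. It acts by the same character
on $E_u(F)$ for any $F$ with generic local system $\mathcal L_t$, since the other composition
factors of $F$ vanish at $u$. By (b) we have $\chi_{tt'}=\chi_t\chi_{t'}$. The constant
diagram is the unit for the tensor product, so $\chi_1=1$. Hence $\chi_t$ never vanishes. Put
\[
B_t(y,x)=\chi_t(y\circ x),\qquad y\in\Hom(o,u),\quad x\in\Hom(u,o).
\]
This is an analog of Varchenko's matrix \cite{Var}. The simple diagram $I_t$ is generated by
its value at $u$, and it has no nonzero subdiagram vanishing at $u$. Therefore
\begin{equation}\label{eq:rank}
{\rm rank}\,B_t=\dim E_o(I_t)=m(I_t).
\end{equation}

{\em Step 3: an upper bound.} Let $t^1,\dots,t^k$ each differ from $1$ at just one plane,
belonging to $S$. Let $W_i$ be the span of the columns of $B_{t^i}$, viewed as functions of
$y$. We claim that the span of their pointwise products satisfies
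\begin{equation}\label{eq:prod}
\dim(W_1\cdots W_k)\le r(S),
\end{equation}
and that the same bound holds for rows.

Let $T$ be the pointwise tensor product of the $I_{t^i}$. Let $d_L$ be the indicator function
of $\{e:L(e)\subset L\}$. The $d_L$ are linearly independent, and $d_Ld_M=d_{L\cap M}$. By
(a), the dimension function of $I_{t^i}$ is $d_V+d_H$ for some $H\in S$. So $m_L(T)=0$ unless
$L$ is a flat of $S$. By (F1), $T$ and all its subquotients are constructible with respect to
$S$.

The space $W_1\cdots W_k$ is the value at $o$ of the quotient of $T$ by its largest subdiagram
vanishing at $u$. This quotient embeds into $Rj_*j^*T$, which proves \eqref{eq:prod}. For
rows, the corresponding space is dual to the value at $o$ of the subdiagram generated by
$E_u(T)$. This subdiagram is a quotient of $j_!j^*T$, which gives the same bound.

{\em Step 4: signs.} Let $t$ differ from $1$ only at $H$, and let $W$ be the span of the
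columns of $B_t$. Then $\dim W=2$ by \eqref{eq:rank}, and $\dim(W\cdot W)\le2$ by
\eqref{eq:prod}. So the ratio of two independent columns takes exactly two values. This
defines a surjection $\sigma_H:\Hom(o,u)\to\{\pm\}$. The space $W$ consists of all functions
of $\sigma_H$, multiplied by a fixed nowhere vanishing function. Applying \eqref{eq:prod} to
two values of $t_H$ shows that the partition given by $\sigma_H$ does not depend on $t_H$.

The rows give $\tau_H:\Hom(u,o)\to\{\pm\}$ in the same way. After rescaling rows and columns
we therefore have
\[
B_t(y,x)=M_{H,t_H}(\sigma_H(y),\tau_H(x)),
\]
where $M_{H,t_H}$ is an invertible $2\times2$ matrix with nonzero entries. Let $Y$ and $Z$ be
the images of $(\sigma_H)_{H\in\Hc}$ and $(\tau_H)_{H\in\Hc}$ in $\{\pm\}^\Hc$.

The product of the spaces $W$ over all $H\in S$ has dimension $|Y_S|$. This is at most $r(S)$
by \eqref{eq:prod}. The product contains the columns of $B_t$ for a nonresonant $t$, so its
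dimension is at least $r(S)$ by \eqref{eq:rank}. This proves ($Y1$), and likewise
$|Z_S|=r(S)$.

{\em Step 5: triples.} Let $t$ differ from $1$ exactly on a triple $D$. Up to rescaling and
repetition of rows and columns, $B_t$ is the $6\times6$ submatrix of
$\bigotimes_{H\in D}M_{H,t_H}$ with rows $Y_D$ and columns $Z_D$. By Jacobi's identity, it is
singular if and only if the complementary $2\times2$ minor of
$\bigotimes_{H\in D}M_{H,t_H}^{-1}$ vanishes.

Suppose that the two vectors missing from $Y_D$ agree at $H$. Then the factor
$M_{H,t_H}^{-1}$ only rescales the rows or the columns of this minor by nonzero numbers. So the
vanishing of the minor does not depend on $t_H\ne1$. But by Step 1 and \eqref{eq:rank}, the
minor vanishes exactly when the product of the three $t_H$ is $1$. This contradiction proves
($Y2$). \qed

\medskip
The last step is a combinatorial form of Melchior's proof of the Sylvester--Gallai theorem
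\cite{Mel}.

\begin{prop}
No set $Y\subset\{\pm\}^\Hc$ satisfies ($Y1$) and ($Y2$).
\end{prop}

\pf Join two elements of $Y$ by an {\em $H$-edge} if they differ only at $H$. By
\eqref{eq:r}, we have $|Y|=50$, and there are $r(\Hc)-r(\Hc\setminus H)=50-42=8$ edges for
each $H$. So there are $72$ edges. Since $2\cdot72<3\cdot50$, some $y\in Y$ lies on at most two
edges. Their labels lie in one triple $D_0$.

For $H\notin D_0$ we have $r(D_0\cup H)=12=2r(D_0)$. So some $y'\ne y$ in $Y$ agrees with $y$
on $D_0$. Choose $y'$ so that the set $D$ on which it differs from $y$ is minimal. Then
$|D|\ge2$, the set $D$ is disjoint from $D_0$, and $\{y,y'\}$ is a fiber of
$Y\to Y_{\Hc\setminus D}$.

We first show that $D$ is a triple. Let $H,H'\in D$ be distinct, and suppose that the third
member $H''$ of their triple is not in $D$. Put $S=(\Hc\setminus D)\cup\{H,H'\}$. By
\eqref{eq:r},
\[
r(S)-r(S\setminus H)-r(S\setminus H')+r(S\setminus\{H,H'\})=0 .
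\]
By ($Y1$), the left side is a sum over the fibers of $Y_S\to Y_{\Hc\setminus D}$, which are
subsets of a square. A full square contributes $1$, a diagonal pair contributes $-1$, and any
other fiber contributes $0$. By ($Y2$) for $\{H,H',H''\}$, no fiber is a full square. But the
fiber of $y$ is a diagonal pair, which is a contradiction. So $D$ is an affine subspace of
$\Hc$, and hence a triple parallel to $D_0$. Let $D_1$ be the third triple parallel to them.

By ($Y2$), the set $Y_D$ is a hexagon in the cube $\{\pm\}^D$. The fibers of
$Y\to Y_{\Hc\setminus D}$ are subsets of this hexagon. Sum the quantity
$\#\text{edges}-\#\text{vertices}+1$ over these fibers. Since $r(\Hc\setminus D)=28$, the sum
is $24-50+28=2$. A full hexagon contributes $1$, any other fiber contributes at most $0$, and
the fiber $\{y,y'\}$ contributes $-1$. So at least three fibers are full hexagons.

Let $w\in\{\pm\}^{D_0\cup D_1}$ be the base point of a full hexagon. Take $H_0\in D_0$ and
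$H_1\in D_1$. The third member $H$ of their triple lies in $D$, and both signs at $H$ occur
over $w$. By ($Y2$), this determines the product $w(H_0)w(H_1)$. So $w$ is determined up to an
overall sign, and there are at most two full hexagons. This is a contradiction. \qed

\begin{thebibliography}{DHMS}

\bibitem[DHMS]{DHMS} A. D'Agnolo, M. Hien, G. Morando, C. Sabbah, Topological computation of
some Stokes phenomena on the affine line, arXiv:1705.07610.

\bibitem[DHST]{DHST} T. Dyckerhoff, T. Heine, S. Schneider, K. Tolmachov, Lax descent and
foliated Verdier duality, arXiv:2610.29977.

\bibitem[DKS]{DKS} T. Dyckerhoff, M. Kapranov, Y. Soibelman, Perverse sheaves on Riemann
surfaces as Milnor sheaves, arXiv:2012.11388.

\bibitem[GMV]{GMV} S. Gelfand, R. MacPherson, K. Vilonen, Perverse sheaves and quivers,
{\em Duke Math. J.} 83 (1996).

\bibitem[GS]{GS} S. Guillermou, P. Schapira, Microlocal theory of sheaves and Tamarkin's non
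displaceability theorem, arXiv:1106.1576.

\bibitem[Jou]{Jou} J.-P. Jouanolou, Une suite exacte de Mayer--Vietoris en K-th\'eorie
alg\'ebrique, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[KaS]{KaS} M. Kashiwara, P. Schapira, {\em Sheaves on Manifolds}, Springer, 1990.

\bibitem[KNPS]{KNPS} L. Katzarkov, A. Noll, P. Pandit, C. Simpson, Harmonic maps to buildings
and the WKB problem, {\em Comm. Math. Phys.} 336 (2015).

\bibitem[KS1]{KS1} M. Kapranov, V. Schechtman, Perverse sheaves over real hyperplane
arrangements, {\em Ann. of Math.} 183 (2016); arXiv:1403.5800.

\bibitem[KS2]{KS2} M. Kapranov, V. Schechtman, Perverse sheaves over real hyperplane
arrangements II, {\em Publ. RIMS} 58 (2022), 793--816; arXiv:1910.01677.

\bibitem[Mel]{Mel} E. Melchior, \"Uber Vielseite der projektiven Ebene,
{\em Deutsche Math.} 5 (1941).

\bibitem[MV]{MV} R. MacPherson, K. Vilonen, Elementary construction of perverse sheaves,
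{\em Invent. Math.} 84 (1986).

\bibitem[Sab]{Sab} C. Sabbah, Differential systems of pure Gaussian type,
{\em Izv. Math.} 80 (2016).

\bibitem[Sch]{Sch} J. Sch\"urmann, {\em Topology of Singular Spaces and Constructible
Sheaves}, Birkh\"auser, 2003.

\bibitem[STZ]{STZ} V. Shende, D. Treumann, E. Zaslow, Legendrian knots and constructible
sheaves, {\em Invent. Math.} 207 (2017).

\bibitem[Tam]{Tam} D. Tamarkin, Microlocal condition for non-displaceability,
arXiv:0809.1584.

\bibitem[Tei]{Tei} B. Teissier, Vari\'et\'es polaires II, Lecture Notes in Math. 961,
Springer, 1982.

\bibitem[Tro]{Tro} D. Trotman, Une version microlocale de la condition $(w)$ de Verdier,
{\em Ann. Inst. Fourier} 39 (1989).

\bibitem[Var]{Var} A. Varchenko, Bilinear form of real configuration of hyperplanes,
{\em Adv. Math.} 97 (1993).

\bibitem[Vyb]{Vyb} M. Vybornov, Constructible sheaves on simplicial complexes and Koszul
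duality, {\em Math. Res. Lett.} 5 (1998).

\end{thebibliography}
\end{document}
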